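# The Airy experiment: global asymptotic equivalence for the classical spiked models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the eigenvalues in James's five problems of multivariate analysis and in the spiked GOE, with any fixed number of spikes. We prove that in high dimension all six experiments are asymptotically equivalent, in Le Cam's distance, to the observation of one spiked Airy point process. The equivalence is global: the spikes range over a fixed interval, may lie below, at or above the phase transition, and may coincide. We compute the likelihood of the Airy experiment and find every local limit experiment. At the transition, any diverging number of top eigenvalues is asymptotically sufficient, but even for one spike no fixed number is sufficient in the limit.

## 1. Introduction

### 1.1 The models

Fix $k\ge1$ and $M<\infty$. The parameter set is $\mathcal T=\{M\ge\theta_1\ge\dots\ge\theta_k\ge0\}$. Write $\Theta=\operatorname{diag}\theta$, padded with zeros when necessary. The dimension $p$ tends to infinity, $c_1=p/n_1$ and $c_2=p/n_2$ stay in a compact subset of $(0,1)$, and $N=n_1+n_2$.

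Let $\mathrm{GOE}_m$ be a symmetric $m\times m$ matrix with independent $N(0,1)$ diagonal and $N(0,\frac12)$ off-diagonal entries. Let $B\sim W_p(n_2,I)$ be independent of $A$. The third argument of a Wishart law is its non-centrality. Following [11, 14], the models are:

| Model | Law of $A$ | Observe the eigenvalues of |
|---|---|---|
| SMD | none | $\Theta+\sqrt{2/p}\,\mathrm{GOE}_p$ |
| PCA | $W_p(n_1,I+\Theta)$ | $A/n_1$ |
| REG$_0$ | $W_p(n_1,I,n_1\Theta)$ | $A/n_1$ |
| SigD | $W_p(n_1,I+\Theta)$ | $(A+B)^{-1}A$ |
| REG | $W_p(n_1,I,n_1\Theta)$ | $(A+B)^{-1}A$ |
| CCA | $W_p(n_1,I,\Omega)$, $\Omega\sim\frac{n_1}NW_k(N,\Theta)$ | $(A+B)^{-1}A$ |

SigD and REG are the two spiked F-ratios of Dharmawansa, Johnstone and Onatski [6]. CCA gives the squared sample canonical correlations when the population ones are $n_1\theta_i/(n_1\theta_i+N)$. Let $P_{p,\theta}$ be the law of the eigenvalues $\lambda_1\ge\dots\ge\lambda_p$. It does not depend on the directions of the spikes.

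Le Cam's distance $\Delta$ between two experiments is the infimum of the $\epsilon$ such that Markov kernels carry each to within $\epsilon$ of the other in total variation, uniformly in the parameter. If $\Delta\to0$, the experiments have asymptotically the same attainable risks in all decision problems with uniformly bounded loss [16].

### 1.2 Previous results

**Above the threshold.** The paper [6] proves local asymptotic normality for the F-ratios around one fixed super-critical spike. Its 2018 version extends this Gaussian limit to $k$ spikes. The authors' aim is an asymptotic form of the "ideal decision-theoretic approach", which works with the joint law of all the eigenvalues.

**Below the threshold.** For fixed sub-critical spikes the log-likelihood converges to a Gaussian process. This is due to Onatski, Moreira and Hallin [18] for PCA, and to Johnstone and Onatski [14] for all six models with one spike. See also [2].

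**At the threshold.** The limit law of the top eigenvalues is known [1, 3]. Bykhovskaya, Gorin and Sodin [5] describe it through an "Airy–Green function" and build confidence intervals from individual eigenvalues. The limiting point process determines the number of critical spikes [8]. For one spike in SMD, the log-likelihood ratio against $\theta=0$ has diverging fluctuations whose limit laws are known [13, 15, 7]. Du and Huang [7] also find the Airy limit of the associated spherical Gibbs overlap.

To our knowledge, no limit experiment was known in the critical window, at intermediate distances from it, for tied super-critical spikes, or for spikes on both sides of the threshold. Nor was any approximation known that is uniform across the transition.

### 1.3 Results

For SMD put $\theta_\pm=\pm1$ and $v(\theta)=2\theta^2/(\theta^2-1)$. For the other models, taking $c_2=0$ in PCA and REG$_0$, put
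$$r=\sqrt{c_1+c_2-c_1c_2},\qquad \theta_\pm=\frac{c_2\pm r}{1-c_2},\qquad v_0(\theta)=\frac{2r^2\theta^2(1+\theta)^2}{\theta^2-c_2(1+\theta)^2-c_1},$$
and $v=v_0-v_1$, where
$$v_1=0\ \ (\text{PCA, SigD}),\qquad v_1=2c_1\theta^2\ \ (\text{REG}_0,\text{ REG}),\qquad v_1=\frac{2c_1^2\theta^2}{c_1+c_2}\ \ (\text{CCA}).$$
The threshold is $\theta_+$. Define $\beta>0$ by $\beta^{-3}=\lim_{\theta\downarrow\theta_+}(\theta-\theta_+)v(\theta)$, and set
$$\psi(\theta)=\begin{cases}\beta(\theta_+-\theta_-)\dfrac{\theta-\theta_+}{\theta-\theta_-},&\theta\le\theta_+,\\[2mm]\Big(\dfrac32\displaystyle\int_{\theta_+}^\theta v(x)^{-1/2}dx\Big)^{2/3},&\theta\ge\theta_+,\end{cases}\qquad w_i=w_i(\theta)=p^{1/3}\psi(\theta_i).$$
The function $\psi$ is $C^1$ with positive derivative, and $\psi'(\theta_+)=\beta$.

For $w\in\mathbb R^k$ let $\mathsf A_w$ be the limit law of $(p^{2/3}(\lambda_j-2))_{j\ge1}$ in SMD with $\theta_i=1+w_ip^{-1/3}$. This is the spiked Airy process of Bloemendal and Virág [3]. We call $(\mathsf A_w)$ the *Airy experiment*.

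**Theorem 1 (global equivalence).** In each of the six models,
$$\Delta\big((P_{p,\theta})_{\theta\in\mathcal T},\ (\mathsf A_{w(\theta)})_{\theta\in\mathcal T}\big)\longrightarrow0 .$$

The model and the dimensions thus enter only through the change of parameter $\theta\mapsto w$.

To state the likelihood, call a configuration $a=(a_1\ge a_2\ge\cdots)$ *admissible* if $\sum(1+a_j^2)^{-1}<\infty$ and, for some real $c$, necessarily unique,
$$m_a(\zeta)=c+\sum_j\Big(\frac1{\zeta-a_j}+\frac{a_j}{1+a_j^2}\Big)\quad\text{satisfies}\quad \lim_{n\to\infty}\big(m_a(\mathrm i2^n)+\sqrt{\mathrm i2^n}\big)=0 .$$
With $y_j$ independent $N(0,I_k)$ vectors, define the matrix version of the Airy–Green function of [5],
$$G_a(\zeta)=m_a(\zeta)I+\sum_j\frac{y_jy_j^\top-I}{\zeta-a_j}.$$
For fixed $a$, let $f_a$ be the density of $G_a(a_1+1)$ on the symmetric $k\times k$ matrices.

**Theorem 2 (the Airy likelihood).** Each $\mathsf A_w$ is carried by admissible configurations, and $f_a$ is continuous and positive. The laws $\mathsf A_w$, $w\in\mathbb R^k$, are mutually absolutely continuous, with
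$$\frac{d\mathsf A_w}{d\mathsf A_{0}}(a)=\exp\Big(\frac{a_1+1}2\sum_iw_i-\frac16\sum_iw_i^3\Big)\frac{f_a(\operatorname{diag}w)}{f_a(0)}.$$
For $k=1$, the statistic $(a_1,\dots,a_K)$ is not sufficient for any finite $K$.

The local structure is governed by the metric
$$d(\theta,\theta')=\max_i|\chi(w_i)-\chi(w_i')|,\qquad \chi(w)=\begin{cases}-\log(1-w),&w\le0,\\ w+\frac23w^{3/2},&w\ge0.\end{cases}$$

A *local family* is a finite set of parameter sequences at bounded $d$-distance from each other. Pass to a subsequence along which $c_1,c_2$, the spikes, the numbers $\chi(w_i)$ and their differences converge in $[-\infty,\infty]$. Put $i,i'$ in the same *cluster* if $\chi(w_i)-\chi(w_{i'})$ stays bounded. A cluster $C$ is sub-critical, critical or super-critical according as its $w_i$ tend to $-\infty$, stay bounded or tend to $+\infty$.

Each member of the family has local coordinates $h$. On the critical cluster, $h_i=\lim w_i$. For any other cluster, fix a reference sequence $\theta_C$, bounded away from zero and common to the family, such that the limits
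$$h_i=\lim\big[\chi(w_i)-\chi(p^{1/3}\psi(\theta_C))\big],\qquad i\in C,$$
are finite. We label the members by $h$, allowing repeated labels.

**Theorem 3 (all local limits).** In each model, the experiment given by a local family converges in $\Delta$ to $(\bigotimes_C\mathsf L_{C,h})_h$, where:

- For super-critical $C$, $\mathsf L_{C,h}$ is the law of the spectrum of $\operatorname{diag}h_C+\mathrm{GOE}_{|C|}$.
- For critical $C$, $\mathsf L_{C,h}=\mathsf A_{h_C}$.
- For sub-critical $C$, $\mathsf L_{C,h}$ is the law of $\mathcal Z$ tilted by $\exp\sum_{i\in C}\mathcal Z(h_i)$. Here $\mathcal Z$ is the centered Gaussian process with $\mathcal Z(0)=0$ and $\operatorname{Var}(\mathcal Z(x)-\mathcal Z(y))=\log\cosh\frac{x-y}2$.

Super-critical clusters of size one give the Gaussian shift of [6]. A single sub-critical cluster at fixed distance from the threshold gives the limits of [14, 18].

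**Corollary 4.** The following hold in each model.

(a) Two sequences $P_{p,\theta}$, $P_{p,\theta'}$ are mutually contiguous if $d(\theta,\theta')$ is bounded, and asymptotically singular if $d(\theta,\theta')\to\infty$.

(b) Let $K_p\to\infty$ arbitrarily slowly and fix $L$. On $\{\theta\in\mathcal T:\theta_k\ge\theta_+-Lp^{-1/3}\}$, observing $\lambda_1,\dots,\lambda_{K_p}$ is asymptotically equivalent to observing all the eigenvalues. On $\{\theta_k\ge\theta_++K_pp^{-1/3}\}$ the same holds for $\lambda_1,\dots,\lambda_k$.

So a spike at distance $\varepsilon$ from the threshold can be located to order $\varepsilon$ below the critical window, $p^{-1/3}$ inside it, and $(p\varepsilon)^{-1/2}$ above it, and no better.

**Plan.** We call SMD, PCA and SigD the *basic* models, and Sections 2–4 concern only these. There we treat a single cluster, using two exact formulas with positive integrands in place of contour integrals. Section 5 combines clusters by data processing and reaches the other three models through Wiener's Tauberian theorem. Section 6 constructs an estimator with uniformly tight $d$-error. Section 7 uses it to glue the local approximations.

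We pass to subsequences freely, which is harmless because the limits in Theorem 3 depend only on $h$.

## 2. The null ensembles

### 2.1 Deterministic facts

Let $\mu_1\ge\dots\ge\mu_p$ be the eigenvalues when $\theta=0$. Their density is proportional to $\prod_{i<j}|\mu_i-\mu_j|\prod_j\omega(\mu_j)$, where $\sigma\omega'/\omega=-(p\tau+\sigma')/2$. The table gives $\sigma,\tau$ and defines $b=\tau'-\sigma''/2$, $\eta$ and $z_\theta$.

| | $\sigma(z)$ | $\tau(z)$ | $b$ | $\eta(z)$ | $z_\theta$ |
|---|---|---|---|---|---|
| SMD | $1$ | $z$ | $1$ | $0$ | $\theta+1/\theta$ |
| PCA | $z$ | $(z-1+c_1)/c_1$ | $1/c_1$ | $1$ | $(1+\theta)(c_1+\theta)/\theta$ |
| SigD | $z(1-z)$ | $(b-1)z+1-1/c_1$ | $1/c_1+1/c_2-1$ | $1-z$ | $\frac{(1+\theta)(c_1+\theta)}{\theta(1+c_1/c_2+\theta)}$ |

Let $\rho$ be the semicircle, Marchenko–Pastur or Wachter law for the current $c_1,c_2$, with support $[E_-,E_+]$. The polynomial $\Pi_z(x)=\sigma(z)x^2-\tau(z)x+b$ has the roots
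$$g(z)=\int\frac{d\rho(x)}{z-x},\qquad \tilde g=\frac b{\sigma g}.$$
The function $q=\sigma(\tilde g-g)=\tau-2\sigma g$ is a positive multiple of $\sqrt{(z-E_+)(z-E_-)}$. Hence $g(z)=g(E_+)-\alpha\sqrt{z-E_+}+O(|z-E_+|)$ with $\alpha>0$. Put
$$\gamma=\sigma g-\eta,\qquad t(\theta,z)=\frac b{1/\theta+\eta(z)},\qquad \xi(z)=\sqrt{\frac{z-E_+}{z-E_-}},\qquad\kappa_0=(\alpha p)^{-2/3}.$$

The equation $y^2-\tau y+b\sigma=0$ has the roots $\sigma g$ and $b/g$. Substitution shows that $y=1/\theta+\eta(z)$ solves it at $z=z_\theta$. The map $\theta\mapsto z_\theta$ has degree two, a pole at $0$, and critical points $\theta_\pm$ with values $E_\pm$. Therefore
$$\gamma(z_\theta)=1/\theta,\qquad t(\theta,z_\theta)=\tilde g(z_\theta)\qquad(\theta\ge\theta_+),\tag{2.1}$$
$$t(\theta,z_\theta)=g(z_\theta),\qquad\xi(z_\theta)=\frac{1-\theta/\theta_+}{1-\theta/\theta_-}\qquad(0<\theta\le\theta_+).\tag{2.2}$$
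Write $\dot z_\theta=dz_\theta/d\theta$. Differentiating the first identity in (2.1) and substituting from the table gives
$$v(\theta)=2\theta^4\,[\sigma^2(-g'-g^2)](z_\theta)=\frac2{\dot z_\theta\,(\partial_\theta t)(\theta,z_\theta)}\qquad(\theta>\theta_+).\tag{2.3}$$
Letting $\theta\downarrow\theta_+$ and using $\sigma g^2=b$ at $E_+$ gives
$$\beta p^{1/3}=\frac{p\kappa_0}{\sigma(E_+)\theta_+^2}=p\kappa_0\,(\partial_\theta t)(\theta_+,E_+).\tag{2.4}$$

Up to a real constant, $\gamma(z)=\int\sigma(x)(z-x)^{-1}d\rho(x)$. So for $z=E_++\kappa\zeta$, with $\kappa$ bounded, $\zeta$ in a compact subset of $\mathbb C^+$ and $0\le\theta\le M$,
$$|\operatorname{Im}g|\asymp|\operatorname{Im}\gamma|\asymp|q|\asymp\sqrt\kappa,\qquad|1-\theta\gamma(z)|\asymp|\theta-\theta_+|+\sqrt\kappa.\tag{2.5}$$
For the last lower bound, combine $|1-\theta\gamma|\ge c\theta\sqrt\kappa$ with $|1-\theta\gamma|\ge|1-\theta/\theta_+|-C\theta\sqrt\kappa$.

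Finally, the definitions of $\psi$ and $\chi$ show that, for $i\in C$,
$$\frac{\xi(z_{\theta_i})}{\xi(z_{\theta_C})}\to e^{-h_i}\ \ (C\text{ sub-critical}),\qquad\theta_i=\theta_C+\sqrt{\frac{v(\theta_C)}p}\,(h_i+o(1))\ \ (C\text{ super-critical}).\tag{2.6}$$

### 2.2 Fluctuations on all scales

Put $s(z)=p^{-1}\sum_j(z-\mu_j)^{-1}$ and
$$\delta_\kappa(\zeta)=p\kappa\,(s-g)(E_++\kappa\zeta),\qquad m_p(\zeta)=p\kappa_0\big(s(E_++\kappa_0\zeta)-g(E_+)\big).$$
Then $m_p(\zeta)=\delta_{\kappa_0}(\zeta)-\sqrt\zeta+o(1)$. A superscript $\theta$ will denote the same functions formed from the $\lambda_j$.

We import one limit theorem, from [19] for SMD and PCA and from [10] for SigD:

> The sequence $((\mu_j-E_+)/\kappa_0)_{j\ge1}$ converges in finite-dimensional distributions to the Airy$_1$ point process $a^0$.

The next two lemmas use the loop equation, following Johansson [12] and the moment argument of Bourgade, Mody and Pain [4].

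**Lemma 5.** For each integer $l\ge1$, uniformly for bounded $\kappa>0$ and for $|\zeta|=1$ with $\operatorname{Im}\zeta>0$,
$$\|\delta_\kappa(\zeta)\|_{L^{2l}}\le C(\operatorname{Im}\zeta)^{-C}.$$

*Proof.* Let $z=E_++\kappa\zeta$ and $\varphi(x)=\sigma(x)/(z-x)$. Then
$$\frac{\varphi(x)-\varphi(y)}{x-y}=\frac{\sigma(z)}{(z-x)(z-y)}-\frac{\sigma''}2 .$$
Integrate by parts along the vector field $(\varphi(\mu_j))_j$. There are no boundary terms, since $\sigma\omega$ vanishes at the ends of its support. For smooth symmetric $F$, bounded with bounded derivatives, we get
$$\mathbb E\big[F\,(p^2\Pi_z(s)+pQ)\big]=-2\,\mathbb E\sum_j\varphi(\mu_j)\partial_jF,\qquad Q=\tfrac12\sigma''-(\sigma s)'(z).\tag{2.7}$$

In the rest of this proof, constants may depend polynomially on $1/\operatorname{Im}\zeta$. Put $x=|s-g|$ and $u=x+\sqrt\kappa$. Up to a real constant, $\sigma s=p^{-1}\sum\varphi(\mu_j)+\eta(z)$, so $\operatorname{Im}(\sigma s)\le0$. On the other hand, $\operatorname{Im}(\sigma\tilde g)=\operatorname{Im}(b/g)\ge c\sqrt\kappa$. Thus $|s-\tilde g|\ge c\sqrt\kappa$. Since $|g-\tilde g|\le C\sqrt\kappa$, it follows that $|s-\tilde g|\ge cu$. Consequently
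$$|\Pi_z(s)|\ge cxu,\qquad|\Pi_z'(s)|\le Cu,\qquad\frac1p\sum_j|z-\mu_j|^{-2}=\frac{|\operatorname{Im}s|}{\operatorname{Im}z}\le\frac{Cu}\kappa .$$
Also $|Q|\le Cu/\kappa$ and $|\varphi(\mu_j)|\le C/\kappa$.

Write $\Pi=\Pi_z(s)$ and take $F=\Pi^{l-1}\bar\Pi^l$ in (2.7). This gives
$$\mathbb E|\Pi|^{2l}\le C\,\mathbb E\Big[\frac u{p\kappa}|\Pi|^{2l-1}+\Big(\frac u{p\kappa}\Big)^2|\Pi|^{2l-2}\Big].$$
By Hölder's inequality, $\|\Pi\|_{2l}\le C(\|x\|_{2l}+\sqrt\kappa)/(p\kappa)$. The lower bound on $|\Pi|$ gives $\|\Pi\|_{2l}\ge c\|x\|_{2l}(\|x\|_{2l}+\sqrt\kappa)$. Hence $\|x\|_{2l}\le C/(p\kappa)$. ∎

Convergence of analytic functions will always mean locally uniform convergence.

**Lemma 6.**

(a) For $\kappa_0\le\kappa'\le\kappa\le C$ and $\zeta,\zeta'\in\{\pm\mathrm i\}$, we have $|\operatorname{Cov}(\delta_\kappa(\zeta),\delta_{\kappa'}(\zeta'))|\le C\sqrt{\kappa'/\kappa}$.

(b) The process $a^0$ is a.s. admissible, and $m_p\Rightarrow m_{a^0}$ on $\mathbb C^+$, jointly with the edge eigenvalues.

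(c) If $\kappa_0\ll\kappa\le C$, then along a subsequence $\delta_\kappa$ converges on $\mathbb C\setminus(-\infty,0]$ to a Gaussian analytic function with bilinear covariance
$$-2\lim\partial_\zeta\partial_{\zeta'}\log\big(\xi(E_++\kappa\zeta)+\xi(E_++\kappa\zeta')\big).$$
For finitely many such scales whose ratios tend to $0$ or $\infty$, the limits and $a^0$ are independent.

*Proof.* Insert $\Pi_z(s)=\sigma(s-g)^2-q(s-g)$ in (2.7) and multiply by $\kappa/(pq)$. For non-real $\zeta$, Lemma 5 and Cauchy's estimate give
$$\mathbb E\big[F\,(\delta_\kappa(\zeta)-e_1-e_2)\big]=\frac{2\kappa}{pq(z)}\,\mathbb E\sum_j\varphi(\mu_j)\partial_jF.\tag{2.8}$$
Here $e_1=\kappa(\sigma''/2-(\sigma g)')/q$ is deterministic and bounded, and $\|e_2\|_2\le C/(p\kappa^{3/2})$.

Let $F$ depend on values $\delta_{\kappa'}(\zeta')$ with $\kappa_0\le\kappa'\le\kappa$, and write $z'=E_++\kappa'\zeta'$. On the right of (2.8), the partial derivative of $F$ in such a value is multiplied by
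$$\mathcal K=\frac{2\kappa\kappa'}{pq(z)}\sum_j\frac{\sigma(\mu_j)}{(z-\mu_j)(z'-\mu_j)^2}.$$
We have $|\mathcal K|\le C\kappa^{-1/2}|\operatorname{Im}s(z')|$, so $\|\mathcal K\|_2\le C\sqrt{\kappa'/\kappa}$. Taking $F=\delta_{\kappa'}(\zeta')-\mathbb E\delta_{\kappa'}(\zeta')$ proves (a), because $1/(p\kappa^{3/2})\le C\sqrt{\kappa'/\kappa}$.

(b) By Lemma 5, $m_p$ is tight. For any subsequential limit $m$, the function $-m$ is a Nevanlinna function with representing measure $\sum_j\delta_{a_j^0}$. Lemma 5 also gives $\mathbb E|m(\mathrm iy)+\sqrt{\mathrm iy}|\le C/y$. So $m(\mathrm i2^n)+\sqrt{\mathrm i2^n}\to0$ a.s. This excludes a linear term in the Nevanlinna representation and fixes the constant. Thus $m=m_{a^0}$.

(c) Lemma 5 gives tightness off the real axis. On a disc with diameter $[x,y]\subset(0,\infty)$, the function $\delta_\kappa$ is analytic with probability tending to one. Cauchy's formula for $(\zeta-x)^n(\zeta-y)^n\delta_\kappa(\zeta)$, with $n$ large, then gives tightness inside the disc.

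When $\kappa'=\kappa$, partial fractions, Lemma 5 and $\sigma g=(\tau-q)/2$ give, up to $o(1)$ in $L^2$,
$$\mathcal K=-\frac{\kappa^2}{q(z)}\,\partial_{z'}\frac{q(z)-q(z')}{z-z'}=-2\kappa^2\partial_z\partial_{z'}\log(\xi(z)+\xi(z')).$$
To check the second equality, normalize $E_\pm=\pm2$ and put $z=u+1/u$. Then $q\propto1/u-u$ and $\xi=(1-u)/(1+u)$.

Let $X$ be a real linear combination of real and imaginary parts of values at the largest scale. Let $X'$ be such a combination at the smaller scales, including $\kappa_0$. By (2.8), the limit $\phi(x)$ of $\mathbb Ee^{\mathrm ixX+\mathrm iX'}$ satisfies $\phi'(x)=(\mathrm i\,e-xV)\phi(x)$. Here $e$ and $V$ do not depend on $X'$, and $V$ is the stated variance of $X$. So the limit at the largest scale is Gaussian and independent of the rest. Induct on the scales, noting that $m_{a^0}$ determines $a^0$. Real $\zeta$ follow by continuity. ∎

## 3. One statistic for each cluster

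Let $X_0=\operatorname{diag}\mu$, and let $V$ be an independent uniform $p\times k$ orthonormal frame. In SMD the $\lambda_j$ are distributed as the eigenvalues of $X_0+V\Theta V^\top$. In PCA they are the eigenvalues of
$$F_0+F_0^{1/2}V\Theta V^\top F_0^{1/2},\qquad F_0=X_0 .$$
In SigD the same holds for $\lambda_j/(1-\lambda_j)$, with $F_0=X_0(I-X_0)^{-1}$. Indeed, let $\Sigma=I+\Theta$ and conjugate $F_0$ by a Haar matrix. Then $F=\Sigma^{1/2}F_0\Sigma^{1/2}$ has density proportional to $\det F^{(n_1-p-1)/2}\det(I+\Sigma^{-1}F)^{-N/2}$, which yields James's eigenvalue density [11].

Put $\Gamma(z)=\sigma(z)V^\top(z-X_0)^{-1}V-\eta(z)I$. In this coupling $\mu_j\le\lambda_j\le\mu_{j-k}$, and
$$\prod_j\frac{z-\lambda_j}{z-\mu_j}=c\,\det(I-\Theta\Gamma(z)),\qquad p\,|s^\theta(z)-s(z)|\le\frac{\pi k}{|\operatorname{Im}z|},\tag{3.1}$$
with $c$ independent of $z$. Delete any zero spikes. For real $z>\mu_1$, with $z<1$ in SigD, Schur complementation gives
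$$\#\{j:\lambda_j>z\}=\#\{\text{positive eigenvalues of }\Gamma(z)-\Theta^{-1}\}.\tag{3.2}$$

Realize the rows of $V$ as $p^{-1/2}y_j^\top U$, where $U=(p^{-1}\sum y_jy_j^\top)^{-1/2}=I+O_P(p^{-1/2})$. Then
$$\Gamma=(\sigma s-\eta)I+\sigma\,URU,\qquad R(z)=\frac1p\sum_j\Big(\frac1{z-\mu_j}-s(z)\Big)(y_jy_j^\top-I).\tag{3.3}$$
Given $\mu$, the second moment of $R$ is at most $Cp^{-2}\sum|z-\mu_j|^{-2}$. Put $D_\kappa=p^{-1/2}\kappa^{-1/4}$. Lemmas 5 and 6 show that for $\kappa_0\ll\kappa\le C$, locally uniformly in $\zeta\notin(-\infty,0]$,
$$\Gamma(E_++\kappa\zeta)=\gamma(E_++\kappa\zeta)I+O_P(D_\kappa),\qquad\frac1{p\kappa}\ll D_\kappa\ll\sqrt\kappa.\tag{3.4}$$

Now take a local family, and let $k_+$ be its number of super-critical spikes. For a non-critical cluster put $\kappa_C=z_{\theta_C}-E_+\asymp(\theta_C-\theta_+)^2$. Define
$$T_C=\begin{cases}\Big(\dfrac{\lambda_i-z_{\theta_C}}{\dot z_{\theta_C}\sqrt{v(\theta_C)/p}}\Big)_{i\in C},&C\text{ super-critical},\\[2mm] m_p^\theta\text{ on }\mathbb C^+,&C\text{ critical},\\[1mm] \delta^\theta_{\kappa_C}\text{ on }\mathbb C^+,&C\text{ sub-critical}.\end{cases}$$

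**Proposition 7.** We have $\lambda_{k_++1}\le E_++O_P(\kappa_0)$. Along a subsequence, the $T_C$ converge jointly to independent limits:

- A super-critical $T_C$ has limit law $\mathsf L_{C,h}$.
- The critical $T_C$ has limit $m_a$, where $a\sim\mathsf A_{h_C}$ is admissible and is the limit of $((\lambda_{k_++j}-E_+)/\kappa_0)_j$.
- A sub-critical $T_C$ has the limit in Lemma 6(c) plus a deterministic function.

Up to a translation independent of $h$, the limit law of $T_C$ is the same as in the model that has only the spikes in $C$.

*Proof.* Let $\kappa_0\ll\kappa\ll1$. By (3.4), with probability tending to one, $\Gamma(E_++\kappa)-\Theta^{-1}$ is negative definite on the coordinates $i>k_+$. Then (3.2) gives $\lambda_{k_++1}\le E_++\kappa$. As the sequence $\kappa$ is arbitrary, the first claim follows.

*Super-critical clusters.* Write $v=v(\theta_C)$, so that $\sqrt{v/p}\asymp D_{\kappa_C}$. Take $z=z_{\theta_C}+x\dot z_{\theta_C}\sqrt{v/p}$ with $x$ fixed. Since $z-z_{\theta_C}=o(\kappa_C)$, equations (2.1), (2.6) and (3.3) give
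$$\theta_C^2\sqrt{p/v}\,\big(\Gamma(z)-\Theta^{-1}\big)=\operatorname{diag}(\ell_i)+\theta_C^2\sqrt{p/v}\,(\sigma R)(z_{\theta_C})+o_P(1).$$
Here $\ell_i\to h_i-x$ on $C$, $\ell_i\to+\infty$ on higher clusters, and $\ell_i\to-\infty$ on lower ones.

Given $\mu$, the diagonal entries of $\sigma R$ have variance $2\sigma^2(-s'-s^2)/p$. The coefficients in (3.3) are $O_P(1/(p\kappa_C))=o_P(D_{\kappa_C})$. By (2.3) and Lindeberg's theorem, the middle term above converges to $\mathrm{GOE}_k$ conditionally on $\mu$. Take the Schur complement of the diverging entries and apply (3.2) at finitely many $x$. This gives the limit of $T_C$.

*The critical cluster.* Use a Skorokhod representation for Lemma 6(b), and let $a_j^{0,p}=(\mu_j-E_+)/\kappa_0$. The vectors $((\zeta-a_j^{0,p})^{-1})_j$ converge coordinatewise. Their squared norms $-\operatorname{Im}m_p(\zeta)/\operatorname{Im}\zeta$ converge to that of the limit, so they converge in $\ell^2$. Thus (3.3) gives
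$$\frac{p\kappa_0}{\sigma(E_+)}\big(\Gamma(E_++\kappa_0\zeta)-\Theta^{-1}\big)=\operatorname{diag}(\ell_i)+G_{a^0}(\zeta)+o_P(1).$$
By (2.4), $\ell_i\to h_i$ on $C$ and $|\ell_i|\to\infty$ elsewhere. Divide the determinant by $\prod_{i\notin C}\ell_i$ and use (3.1):
$$m_p^\theta\Rightarrow m_{a^0}+\partial_\zeta\log\det\big(\operatorname{diag}h_C+G_{a^0}(\zeta)_{CC}\big).\tag{3.5}$$
The determinant has no zeros in $\mathbb C^+$, since $\operatorname{Im}G_{a^0}$ is negative definite there.

By interlacing and the first claim, the rescaled $\lambda_{k_++j}$ are tight. They therefore converge to the poles $a$ of (3.5). By (3.1), the limit (3.5) differs from $m_{a^0}$ by at most $\pi k/\operatorname{Im}\zeta$. So $a$ is admissible and the limit is $m_a$. Its law depends only on $h_C$, and the SMD case identifies the law of $a$ as $\mathsf A_{h_C}$.

*Sub-critical clusters.* With $\kappa=\kappa_C$, equations (2.5), (3.1) and (3.4) give
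$$\delta_\kappa^\theta(\zeta)=\delta_\kappa(\zeta)+\sum_{i=1}^k\partial_\zeta\log\big(1-\theta_i\gamma(E_++\kappa\zeta)\big)+o_P(1).$$
The summands are deterministic and locally bounded. Between two members $\theta,\theta'$ of the family, the $i$th summand changes by at most
$$\frac{C\sqrt\kappa\,|\theta_i-\theta_i'|}{(|\theta_i-\theta_+|+\sqrt\kappa)^2}.$$
This tends to zero for $i\notin C$. If $i$ is super-critical, then $|\theta_i-\theta_i'|=o(|\theta_i-\theta_+|)$. If $i$ is critical, then $|\theta_i-\theta_i'|=o(\sqrt\kappa)$. If $i$ is in another sub-critical cluster, then $|\theta_i-\theta_i'|=O(|\theta_i-\theta_+|)$ and $|\theta_i-\theta_+|/\sqrt\kappa$ tends to $0$ or $\infty$.

*Independence.* The sub-critical limits and $a^0$ are independent by Lemma 6(c). Given $\mu$, the blocks $R_{CC}$ use disjoint coordinates of the $y_j$ and are independent. The super-critical blocks have non-random conditional limit laws. Together these facts give joint independence. ∎

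## 4. The likelihood for one cluster

### 4.1 Two lemmas on experiments

Let $h$ range over a finite set. Say that statistics $T_p$ *realize* a family $(Q_h)$ of mutually absolutely continuous laws if, under each $P_{p,h}$ and for each $h'$,
$$\Big(T_p,\frac{dP_{p,h'}}{dP_{p,h}}\Big)\Rightarrow\Big(T,\frac{dQ_{h'}}{dQ_h}(T)\Big),\qquad T\sim Q_h.\tag{4.1}$$
This implies mutual contiguity. It also implies convergence in $\Delta$, which for finite parameter sets is equivalent to convergence in law of the likelihood ratios [16].

**Lemma 8.** Suppose that, on events of probability tending to one under every $P_{p,h}$, the densities factor as $c_p(h)\,b_p(\lambda)\,\Phi_{p,h}(\lambda)$. Suppose also that under each $P_{p,h'}$,
$$(T_p,(\Phi_{p,h})_h)\Rightarrow(T,(\Phi_h(T))_h),\qquad T\sim Q_{h'},\qquad0<\Phi_h(T)<\infty\ \text{a.s.}$$
Then $T_p$ realizes $(Q_h)$.

*Proof.* The ratio $dP_{p,h'}/dP_{p,h}$ is tight under $P_{p,h}$, so $c_p(h')/c_p(h)$ is bounded. By symmetry it is bounded away from zero. Along a subsequence where it tends to $c$, the likelihood ratios in both directions have positive limits. Le Cam's first lemma gives mutual contiguity. His third lemma gives $dQ_{h'}/dQ_h=c\,\Phi_{h'}/\Phi_h$, which also determines $c$. ∎

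**Lemma 9.** Let $Q,Q'$ be mutually absolutely continuous, and let pairs $(\tilde P_p,\tilde P_p')$ converge in $\Delta$ to $(Q,Q')$. Let $(P_p,P_p')$ be their images under Markov kernels. If $T_p\Rightarrow Q$ under $P_p$ and $T_p\Rightarrow Q'$ under $P_p'$, then $T_p$ realizes $(Q,Q')$.

*Proof.* Kernels preserve contiguity. Let $(T,L)$ be a subsequential limit of $(T_p,dP_p'/dP_p)$ under $P_p$. By Le Cam's third lemma, $\mathbb E[L\mid T]=(dQ'/dQ)(T)$. Kernels can only increase Hellinger affinity, so $\mathbb E\sqrt L\ge\mathbb E\sqrt{\mathbb E[L\mid T]}$. Strict concavity of the square root forces $L=\mathbb E[L\mid T]$. ∎

### 4.2 Two exact formulas

Write $\doteq$ for equality up to a factor depending only on $\theta$ and a factor depending only on $\lambda$. Let $\Lambda=\operatorname{diag}\lambda$ and assume all $\theta_i>0$. The likelihood [11] is
$$L_\theta\doteq\mathbb E_V\exp\big(\tfrac p2\operatorname{tr}t(\Theta)V^\top\Lambda V\big)\quad\text{(SMD, PCA)},$$
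where $t$ does not depend on $z$, and
$$L_\theta\doteq\mathbb E_V\det(I+\Theta^{-1}-V^\top\Lambda V)^{-N/2}\quad\text{(SigD)}.$$

Push the measure $\exp(\frac p2\sum_j\lambda_j|x_j|^2)\,dx$ on $(\mathbb R^k)^p$ forward by $x\mapsto\sum_jx_jx_j^\top$. By polar decomposition, its density at a positive definite $Y$ is
$$J(Y)=c\,\det Y^{(p-k-1)/2}\;\mathbb E_V\exp\big(\tfrac p2\operatorname{tr}YV^\top\Lambda V\big).$$
Hence $L_\theta\doteq\int J\,d\nu_\theta$. In SMD and PCA, $\nu_\theta$ is the point mass at $t(\Theta)$. In SigD, the Wishart integral gives
$$\nu_\theta(dY)=\det Y^{(N-p)/2}\exp\big(-\tfrac p2\operatorname{tr}(I+\Theta^{-1})Y\big)\,dY .$$

Put $\Psi_\theta(Z)=\int e^{p\operatorname{tr}ZY/2}\,\nu_\theta(dY)$, and let $Y_Z$ have the normalized tilted law. In SMD and PCA, $Y_Z=t(\Theta)$. In SigD, for $Z<I+\Theta^{-1}$ and with $N'=bp+k+1$,
$$\Psi_\theta(Z)\propto\det(I+\Theta^{-1}-Z)^{-N'/2},\qquad pY_Z\sim W_k\big(N',(I+\Theta^{-1}-Z)^{-1}\big).$$
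In all cases, for the $Z$ used below and in every $L^l$,
$$Y_Z=b\,(\Theta^{-1}+\eta(Z))^{-1}+O(p^{-1/2}).\tag{4.2}$$

Independently of $Y_Z$, define
$$S_Z=\frac1p\sum_{j=1}^p(Z-\lambda_j)^{-1/2}y_jy_j^\top(Z-\lambda_j)^{-1/2},$$
and let $S_Z'$ be the same sum over $j>k$. Here the $y_j$ are fresh Gaussian vectors, and expectations below are taken with $\lambda$ fixed.

For $Z>\lambda_1I$, multiplying the measure on $(\mathbb R^k)^p$ by $\exp(-\frac p2\sum x_j^\top Zx_j)$ makes it Gaussian. With $f_Z$ the density of $S_Z$, this gives the first formula:
$$L_\theta\doteq\Psi_\theta(Z)\prod_j\det(Z-\lambda_j)^{-1/2}\;\mathbb Ef_Z(Y_Z).\tag{4.3}$$

For the second, write the matrix with columns $x_1,\dots,x_k$ as $W^{1/2}O$, with $O$ orthogonal. Lebesgue measure becomes $c\det W^{-1/2}dW\,dO$, and
$$\sum_{j\le k}\lambda_j|x_j|^2=\operatorname{tr}Z_OW,\qquad Z_O=O\operatorname{diag}(\lambda_1,\dots,\lambda_k)O^\top .$$
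Substitute $W=Y-\sum_{j>k}x_jx_j^\top$. The remaining $x_j$ become Gaussian, with a normalizing constant that depends only on $\lambda$. Thus
$$L_\theta\doteq\int_{O(k)}\Psi_\theta(Z_O)\;\mathbb E\,{\det}_+^{-1/2}(Y_{Z_O}-S'_{Z_O})\,dO.\tag{4.4}$$
Here ${\det}_+^{-1/2}$ is $\det^{-1/2}$ on positive definite matrices and zero elsewhere. For large $p$, both expressions for $J(Y)$ are continuous in $Y$, so they hold at every positive definite $Y$.

We also need a Fourier bound. If $A_j\ge\sqrt{\alpha_j}\,I$ and $H$ are symmetric, and $|H|$ is the Frobenius norm, then
$$\Big|\mathbb E\exp\Big(\mathrm i\operatorname{tr}H\sum_jA_jy_jy_j^\top A_j\Big)\Big|=\prod_j\det\big(I+4(A_jHA_j)^2\big)^{-1/4}\le\prod_j(1+4\alpha_j^2|H|^2)^{-1/4}.\tag{4.5}$$
This has a fixed integrable majorant in either of two cases:

1. More than $k(k+1)$ of the $\alpha_j$ are bounded below.
2. $\max\alpha_j\to0$ and $\sum\alpha_j^2\ge c$. By concavity of the logarithm, the bound is then eventually at most $(1+4\epsilon^2|H|^2)^{-c/(4\epsilon^2)}$, for any fixed $\epsilon>0$.

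### 4.3 Asymptotics

**Proposition 10.** In a basic model, suppose all spikes form one cluster $C$ and are bounded away from zero. Then $T_C$ realizes its limit laws, and these form an experiment equivalent to $(\mathsf L_{C,h})$.

*Proof.* We verify the hypotheses of Lemma 8. For non-critical $C$, write $\kappa=\kappa_C$.

*Sub-critical case.* Since $\lambda_1\le E_++o_P(\kappa)$, interlacing shows that $\delta_\kappa^\theta-\delta_\kappa$ is tight on $\mathbb C\setminus(-\infty,0]$. So the convergence of $T_C$ extends to this domain.

Use (4.3) with $Z=\operatorname{diag}(z_i)$, $z_i=z_{\theta_i}$. This is allowed in SigD because $1+1/\theta_i-z_i=b/g(z_i)>0$. Put $\bar S=\operatorname{diag}g(z_i)$. The matrix $(S_Z-\bar S)/D_\kappa$ has mean $O_P(1/(p\kappa D_\kappa))=o_P(1)$. Its entries are uncorrelated, with variances
$$(1+\mathbf 1_{i=i'})\sqrt\kappa\int\frac{d\rho(x)}{(z_i-x)(z_{i'}-x)}+o_P(1)\asymp1 .$$
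Its coefficients are uniformly $o_P(1)$. By Lindeberg's theorem and case 2 of (4.5), its density converges uniformly, in probability, to a non-random Gaussian density.

By (2.2) and (4.2), the law of $(Y_Z-\bar S)/D_\kappa$ is tight, and it does not depend on $\lambda$. So along a subsequence $D_\kappa^{k(k+1)/2}\,\mathbb Ef_Z(Y_Z)$ tends to a positive constant. With $\zeta_i=(z_i-E_+)/\kappa$, we obtain
$$L_\theta\doteq\exp\Big(-\frac12\sum_i\int_1^{\zeta_i}\delta_\kappa^\theta(\zeta)\,d\zeta+o_P(1)\Big).$$
Lemma 8 applies, and the limiting log-likelihood ratios are jointly Gaussian. By Lemma 6(c), the increment of $-\frac12\int\delta_\kappa^\theta$ between points with $\xi$-values $\xi,\xi'$ has limiting variance $\lim\log\frac{\xi+\xi'}{2\sqrt{\xi\xi'}}$. By (2.6) this is $\log\cosh\frac{h_i-h_{i'}'}2$ for the points $z_{\theta_i},z_{\theta'_{i'}}$. The covariances of the log-likelihood ratios determine a Gaussian experiment, so the limit is $(\mathsf L_{C,h})$.

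*Critical case.* Put $a_j^p=(\lambda_j-E_+)/\kappa_0$ and $\zeta=a_1^p+1$. Use (4.3) with $Z=(E_++\kappa_0\zeta)I$, which does not depend on $\theta$. Then
$$p\kappa_0\big(S_Z-g(E_+)I\big)=m_p^\theta(\zeta)I+\sum_j\frac{y_jy_j^\top-I}{\zeta-a_j^p}.$$
Take a Skorokhod representation for Proposition 7. As in that proof, $((\mathrm i-a_j^p)^{-1})_j$ converges in $\ell^2$, and hence so does $((\zeta-a_j^p)^{-1})_j$. The resolvent identity then gives $m_p^\theta(\zeta)\to m_a(a_1+1)$. By case 1 of (4.5), the density of the displayed matrix converges uniformly to $f_a$, which is continuous.

By (2.4) and (4.2), $p\kappa_0(Y_Z-g(E_+)I)\to\operatorname{diag}h$. Moreover
$$\log\frac{\Psi_\theta(Z)}{\Psi_\theta(E_+I)}=\frac{p\kappa_0\zeta}2\sum_it(\theta_i,E_+)+o(1)=\frac{kp\kappa_0\zeta\,g(E_+)}2+\frac\zeta2\sum_ih_i+o(1).$$
So the factorization in Lemma 8 holds with
$$\Phi_h=\exp\Big(\frac{a_1+1}2\sum_ih_i\Big)f_a(\operatorname{diag}h).\tag{4.6}$$

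It remains to show $f_a>0$. Put $\alpha_j=(a_1+1-a_j)^{-1}$. Then $\sum\alpha_j=\infty$, since otherwise $m_a(\mathrm iy)$ would be bounded as $y\to\infty$. Split $\sum\alpha_j(y_jy_j^\top-I)$ into its odd and even terms. The odd part has a bounded continuous density by (4.5).

A long partial sum of the even part has as its support the positive semidefinite cone shifted by $-(\sum\alpha_j)I$, where the sum runs over the terms included. These sets exhaust the symmetric matrices, while the remainder tends to zero in $L^2$. So the even part has full support, and the convolution $f_a$ is positive everywhere.

*Super-critical case.* Use (4.4). With $v=v(\theta_C)$,
$$Z_O=z_{\theta_C}I+\dot z_{\theta_C}\sqrt{v/p}\;O\operatorname{diag}(T_C)O^\top .$$
Expand $\log\Psi_\theta(Z_O)$ to second order around $(\theta_CI,z_{\theta_C}I)$. The remainder is $O_P(pD_\kappa^3)=o_P(1)$. Terms not involving $\Theta-\theta_CI$ are traces that do not depend on $O$. By (2.3), the mixed term has coefficient $\frac12(\partial_\theta t)\,\dot z_{\theta_C}v=1$. So, uniformly in $O$,
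$$\Psi_\theta(Z_O)\doteq\exp\big(\operatorname{tr}[\operatorname{diag}(h)\,O\operatorname{diag}(T_C)O^\top]+o_P(1)\big).$$

Let $W=(Y_{Z_O}-S'_{Z_O})/(\tilde g-g)(z_{\theta_C})$. The denominator is of order $\sqrt\kappa$. Put $\epsilon_p=D_\kappa/\sqrt\kappa\to0$. By interlacing, $p^{-1}\sum_{j>k}(z-\lambda_j)^{-1}=g(z)+O_P(1/(p\kappa))$ for $|z-z_{\theta_C}|\le\kappa/2$. Combine this with (2.1), (4.2) and case 2 of (4.5). With probability tending to one, given $\lambda$ and uniformly in $O$:

- $\mathbb EW=I+o(1)$;
- $\|W-\mathbb EW\|_{L^l}\le C_l\epsilon_p$ for every $l$, by equivalence of moments for Gaussian quadratic forms;
- the density of $W$ is at most $C\epsilon_p^{-k(k+1)/2}$.

The function ${\det}_+^{-3/4}(W)(1+|W|)^{-n}$ is Lebesgue integrable for large $n$. So for fixed $\epsilon>0$, Hölder's inequality gives
$$\mathbb E\big[{\det}_+^{-1/2}W;\,|W-I|>\epsilon\big]\le C\epsilon_p^{-k(k+1)/3}\,\Big(\mathbb E\big[(1+|W|)^{2n};\,|W-I|>\epsilon\big]\Big)^{1/3}.$$
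The last expectation is smaller than any power of $\epsilon_p$. Hence $\mathbb E\,{\det}_+^{-1/2}W\to1$. Lemma 8 applies with
$$\Phi_h(x)=\int\exp\operatorname{tr}[\operatorname{diag}(h)\,O\operatorname{diag}(x)O^\top]\,dO .$$
In this case and the critical one, Proposition 7 identifies the limit laws. ∎

### 4.4 Proof of Theorem 2

Propositions 7 and 10 give admissibility, the properties of $f_a$, and mutual absolute continuity, with likelihood (4.6) up to a function of $h$. To find that function take SMD, where $E_+=2$. The factor depending only on $\theta$ is exactly
$$\prod_i\theta_i^{-(p-k-1)/2}e^{-p\theta_i^2/4+p\theta_i}.$$
For $\theta_i=1+w_ip^{-1/3}$ this equals $\exp(3kp/4-\sum w_i^3/6+o(1))$. The formula follows.

Let $k=1$, and suppose that $(a_1,\dots,a_K)$ is sufficient. It then a.s. determines the likelihood ratios at all rational $w$, and hence the continuous probability density $f_a$. The Fourier transform of $f_a$ has modulus $\prod_j(1+4\alpha_j^2x^2)^{-1/4}$, which determines every $a_j$. So $a_{K+1}$ is a.s. a function of $a_1,\dots,a_K$.

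By (3.5), the $a_j$ are the zeros of $w+G_{a^0}$. They are simple and differ from the poles $a_j^0$. Condition on $a^0$ and on $y_j$ for $j>K+1$. Inverting the Cauchy matrix $((a_i-a_j^0)^{-1})_{i,j\le K+1}$ expresses $(y_1^2,\dots,y_{K+1}^2)$ as a smooth function of $(a_1,\dots,a_{K+1})$. Smooth maps send null sets to null sets, so $(a_1,\dots,a_{K+1})$ has a density. It therefore cannot lie a.s. on the graph of a function. ∎

## 5. Proof of Theorem 3

### 5.1 Small spikes

In all six models, replacing a small spike $\theta_i$ by zero changes $P_{p,\theta}$ by at most $C\sqrt{\theta_i}$ in total variation.

To see this, reveal the underlying Gaussian data and the directions of the other spikes. Draw the direction or directions of the $i$th spike uniformly from the orthogonal complement. The second moment of the likelihood ratio against $\theta_i=0$ is
$$\mathbb Ee^{p\theta_i^2u^2/2},\qquad\mathbb E(1-\theta_i^2u^2)^{-n_1/2},\qquad\mathbb Ee^{n_1\theta_iuu'},\qquad\mathbb E\Big(1-\frac{n_1\theta_i\,uu'}{n_1\theta_i+N}\Big)^{-N}$$
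in SMD, in PCA and SigD, in REG$_0$ and REG, and in CCA, respectively. Here $u,u'$ are independent inner products of uniform unit vectors in dimension at least $p-k$. Each expression is at most $\mathbb Ee^{C\theta_ip(u^2+u'^2)}\le1+C'\theta_i$, which proves the claim.

Replacing every $\theta_i$ by $\max(\theta_i,\epsilon)$ therefore changes the laws by $O(\sqrt\epsilon)$. It changes $h$ by $O(\epsilon)$, and the sub-critical limit laws are continuous in total variation. So we may assume that the spikes are bounded away from zero.

### 5.2 Several clusters in a basic model

Enlarge the local family so that the clusters can be varied independently. Consider two members that differ only on a cluster $C$.

Delete the variables that carry spikes outside $C$. What remains is a one-cluster model of dimension $p-k+|C|$. Its ratios and normalization change by $O(1/p)$, which does not affect $h_C$.

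The full spectrum is obtained from the reduced spectrum by a Markov kernel that does not depend on the spikes in $C$:

- In SMD, one borders the minor by independent rows whose law is invariant under rotations of the minor.
- In PCA, write $A=Y_1Y_1^\top$. The spectrum determines $Y_1^\top Y_1$ up to conjugation, and the added rows are independent and $O(n_1)$-invariant.
- In SigD, also write $B=Y_2Y_2^\top$. The eigenvalues are the squared cosines of the principal angles between the row space of $(Y_1,Y_2)$ and $\mathbb R^{n_1}$. They determine this space up to $O(n_1)\times O(n_2)$, and the added rows are independent and invariant under that group.

By Proposition 10, the reduced pair converges to $(\mathsf L_{C,h},\mathsf L_{C,h'})$. By Proposition 7, the two limit laws of $T=(T_{C'})_{C'}$ in the full model are products that differ only in the $C$ factor. By Propositions 7 and 10, they form a pair equivalent to $(\mathsf L_{C,h},\mathsf L_{C,h'})$. Lemma 9 shows that $T$ realizes them.

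Property (4.1) says that the likelihood ratio can be approximated in probability by continuous functions of $T$. This survives products and contiguous changes of measure. Changing one cluster at a time, we conclude that $T$ realizes the whole product experiment. This proves Theorem 3 for the basic models.

### 5.3 REG₀, REG and CCA

Call PCA the *partner* of REG$_0$, and SigD the partner of REG and CCA. A superscript $\circ$ refers to the partner. Allow $\Theta$ to be any positive semidefinite $k\times k$ matrix. In terms of the upper left $k\times k$ blocks, put
$$\hat\Theta=\frac{A_{11}}{n_1}-I\qquad\text{or}\qquad\hat\Theta=\frac{n_2}{n_1}B_{11}^{-1/2}A_{11}B_{11}^{-1/2}-I,$$
according as the model has one Wishart matrix or two. Let $v_2(\theta)=2(c_1+c_2)(1+\theta)^2$.

**Lemma 11.**

(a) $P_{p,\Theta}$ is the image of the law of $\hat\Theta$ under a kernel that does not depend on $\Theta$ and is the same for a model and its partner.

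(b) If $\Theta_p$ tends to a diagonal matrix $\Theta_\infty$, then $\sqrt p(\hat\Theta-\Theta_p)$ converges in total variation to a non-degenerate centered Gaussian law $\mathcal G$, determined by the model and $\Theta_\infty$. Take disjoint index sets, on each of which $\Theta_\infty$ has a constant value $\theta$. Under $\mathcal G$ the corresponding diagonal blocks are independent, with laws $\sqrt{v_2(\theta)-v_1(\theta)}\,\mathrm{GOE}$.

*Proof.* (a) The density of $(A,B)$ relative to the null law is a function of $A_{11}$. This settles the case of one Wishart matrix.

Otherwise write $A+B=LL^\top$ with $L$ lower triangular, and put $X=L^{-1}AL^{-\top}$. Under the null, $X$ is orthogonally invariant and independent of $L$ [17, Theorem 3.3.1]. Since $A_{11}=L_{11}X_{11}L_{11}^\top$, the relative density of $X$ is a function of $X_{11}$. So the conditional law of the spectrum of $X$ given $X_{11}$ is the null one. By invariance it depends only on the spectrum of $X_{11}$, which is a function of $\hat\Theta$.

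(b) A standardized central $k\times k$ Wishart matrix converges in total variation to a Gaussian matrix, by Scheffé's lemma. For non-centrality $\Omega$, write
$$A_{11}=(\Omega^{1/2}+Y)(\Omega^{1/2}+Y)^\top+W,$$
with $Y$ a standard Gaussian $k\times k$ matrix and $W\sim W_k(n_1-k,I)$. Given the other variables, $\sqrt p(\hat\Theta-\Theta_p)$ is an affine function of the standardized central Wishart matrix. The linear part converges to an invertible map, and the shift converges in law to a Gaussian matrix. This gives convergence in total variation.

By the delta method, the blocks are independent multiples of GOE. The matrix $A_{11}$ contributes $2c_1(1+\theta)^2$ to the diagonal variance in the central case and $2c_1(1+2\theta)$ in the non-central case. The matrix $B_{11}$ contributes $2c_2(1+\theta)^2$. In CCA, $\Omega$ contributes $2\theta^2p/N$. The sum is $v_2-v_1$. ∎

For $\theta>\theta_+$ we have $v_0\ge v_2$, because $r^2\ge(1-c_2)(c_1+c_2)$. It follows that $v\asymp v_0$. So a model and its partner have equivalent metrics $d$ and the same clusters.

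Use the partner's local coordinates $h$. Let $\mathcal C$ be the set of super-critical clusters with $\lim\theta_C>\theta_+$. Fix a symmetric matrix $H$. The gaps between clusters are much larger than $p^{-1/2}$. So by first-order perturbation theory, the spectrum of $\Theta+H/\sqrt p$ has local coordinates $h[H]$, where
$$h[H]_C=\operatorname{spec}\big(\operatorname{diag}h_C+H_{CC}/\sqrt{v_0}\big)\ \ (C\in\mathcal C),\qquad h[H]_C=h_C\ \ (C\notin\mathcal C).$$
Here and below the variances are evaluated at $\lim\theta_C$.

Let $K^h$ be the kernel that sends $H$ to the following product law. For $C\notin\mathcal C$ the factor is $\mathsf L_{C,h}$. For $C\in\mathcal C$ it is the law of
$$\operatorname{spec}\Big(\operatorname{diag}h_C+\frac{H_{CC}+\sqrt{v_0-v_2}\;\mathrm{GOE}}{\sqrt{v_0}}\Big).$$
By Lemma 11(b), $K^h$ maps the translate $\mathcal G^\circ_H$ of $\mathcal G^\circ$ by $H$ to $\mathsf L_{h[H]}:=\bigotimes_C\mathsf L_{C,h[H]}$.

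It maps $\mathcal G$ to a product law $\mathsf L_h^*$ whose factors for $C\in\mathcal C$ are the laws of $\operatorname{spec}(\operatorname{diag}h_C+\sqrt{v/v_0}\,\mathrm{GOE})$. The model's own coordinates are $\sqrt{v_0/v}\,h_C$ on these clusters and $h_C$ on the others. So, after rescaling, $(\mathsf L_h^*)$ is the limit claimed in Theorem 3.

Wiener's theorem [20, Chapter 9] states that the translates of an integrable function with nowhere vanishing Fourier transform span a dense subspace of $L^1$. Given $\epsilon>0$ and a member $h$, choose a finite real combination with $\|\mathcal G-\sum_nb_n\mathcal G^\circ_{H_n}\|\le\epsilon$. By Lemma 11, and by applying $K^h$,
$$\Big\|P_{p,\Theta}-\sum_nb_nP^\circ_{p,\Theta+H_n/\sqrt p}\Big\|\le\epsilon+o(1),\qquad\Big\|\mathsf L_h^*-\sum_nb_n\mathsf L_{h[H_n]}\Big\|\le\epsilon.\tag{5.1}$$

The partner laws appearing here, over all $h$ and $n$, form a local family. By Section 5.2, there are kernels carrying them to the $\mathsf L_{h[H_n]}$ and back with error $o(1)$. Kernels are linear contractions on signed measures. So the same kernels carry $P_{p,\Theta}$ to $\mathsf L_h^*$ and back with error $2\epsilon+o(1)$. As $\epsilon$ is arbitrary, Theorem 3 is proved. ∎

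## 6. A uniformly tight estimator

**Proposition 12.** In each model there are estimators $\hat\theta$ with
$$\lim_{L\to\infty}\limsup_{p\to\infty}\sup_{\theta\in\mathcal T}P_{p,\theta}\big(d(\hat\theta,\theta)>L\big)=0 .$$

*Proof.* It suffices to prove tightness along an arbitrary parameter sequence. By Lemma 11, a model and its partner are contiguous along any sequence, and their metrics are equivalent. So we may assume the model is basic.

We have $\chi(w_i)=\chi(w_i^+)-\log(1+w_i^-)$. We estimate both terms to within $O_P(1)$ and then take a nearest point of $\mathcal T$.

*Positive parts.* Let $\tilde\theta_i\ge\theta_+$ solve $z_{\tilde\theta_i}=\max(\lambda_i,E_+)$, and put $\tilde w_i=p^{1/3}\psi(\tilde\theta_i)$. By Proposition 7 and (2.6),
$$\chi(\tilde w_i)-\chi(w_i^+)=O_P(1).\tag{6.1}$$

*Negative parts.* We reduce this to a change-point problem. Put $l_i=\lfloor\log(1+w_i^-)\rfloor$, so that $0\le l_1\le\dots\le l_k\le n_*$ for an integer $n_*=\frac13\log p+O(1)$ independent of $\theta$. For $0\le n\le n_*$, let $\kappa(n)=\kappa_0e^{2n}$ and $z(n)=E_++\mathrm i\kappa(n)$. Define
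$$X(n)=\sum_j\log|z(n)-\lambda_j|-\mathbb E\sum_j\log|z(n)-\mu_j|,$$
and let $X^0$ be the same expression with $\mu$ in place of $\lambda$.

The derivative of $X^0$ in $n$ is the centered version of $\operatorname{Re}[2\mathrm i\,\delta_{\kappa(n)}(\mathrm i)]$. So Lemma 6(a) gives $\mathbb E(X^0(n)-X^0(n'))^2\le C|n-n'|$. From now on $n$ is an integer. Dyadic chaining (the Rademacher–Menshov inequality) gives
$$\mathbb E\max_{|n-l|\le2^j}(X^0(n)-X^0(l))^2\le C(j+1)^22^j .$$
Summing Chebyshev's inequality over $j$ shows that, uniformly in $l$,
$$\max_n\big(|X^0(n)-X^0(l)|-|n-l|/4\big)=O_P(1).\tag{6.2}$$

By (3.3) and Lemma 5, on the event $\|U\|\le2$ the quantity $|\Gamma(z(n))-\gamma(z(n))I|/\sqrt{\kappa(n)}$ has mean at most $Ce^{-3n/2}$. For large fixed $n_0$ it is therefore small for all $n\ge n_0$ simultaneously, with probability close to one. For $n\le n_0$, the increments of $X-X^0$ are bounded by (3.1). Now (2.5) and (3.1) give, uniformly in $n$,
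$$X(n)=X^0(n)+c+\sum_i\max\big(n,\log(1+|w_i|)\big)+O_P(1),$$
with $c$ independent of $n$. By (6.1), the statistic
$$\tilde X(n)=X(n)+kn-\sum_i\max(n,\log(1+\tilde w_i))$$
satisfies $\tilde X(n)=X^0(n)+c+\sum_i\max(n,l_i)+O_P(1)$, uniformly in $n$.

For a nondecreasing integer vector $l'\in[0,n_*]^k$, define
$$e_{l'}(n)=\tilde X(n)-\sum_i\max(n,l_i'),\qquad\mathcal R(l')=\max_{i,n}\big(|e_{l'}(n)-e_{l'}(l_i')|-|n-l_i'|/4\big).$$
Let $\hat l$ minimize $\mathcal R$. By (6.2), $\mathcal R(\hat l)\le\mathcal R(l)=O_P(1)$.

The increment of $e_{\hat l}-e_l$ over $[n,n+1]$ is the integer $\#\{i:l_i\le n\}-\#\{i:\hat l_i\le n\}$. Take a maximal interval, of length $L$, on which this integer is nonzero with constant sign. One endpoint is a coordinate of $l$ and the other is a coordinate of $\hat l$. Therefore
$$L\le\mathcal R(l)+\mathcal R(\hat l)+L/2,$$
so $L\le4\mathcal R(l)$. If $l_i\ne\hat l_i$, the interval between them lies in such a maximal interval. Hence $\max_i|\hat l_i-l_i|=O_P(1)$. ∎

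## 7. From local to global

The following is a form of Le Cam's localization argument [16, Chapter 5].

**Lemma 13.** Let $\mathcal E_p$ and $\mathcal F_p$ be experiments indexed by the same bounded set $\mathcal U_p\subset\mathbb R^k$. Assume:

1. Each has an estimator with uniformly tight error.
2. In each, $|u_p-u_p'|\to0$ implies that the total variation distance between the corresponding laws tends to zero.
3. For every finite set of parameter sequences at bounded mutual distance, the $\Delta$-distance between the restricted experiments tends to zero.

Then $\Delta(\mathcal E_p,\mathcal F_p)\to0$.

*Proof.* Fix an integer $R$. The part of $\mathcal U_p$ in any cube of side $R$ has an $\epsilon$-net of bounded size. So assumptions 2 and 3 show that the $\Delta$-distance between the restrictions to such a cube tends to zero, uniformly over cubes. Choose a nearly optimal kernel from $\mathcal E_p$ to $\mathcal F_p$ for each cube.

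Tile $\mathbb R^k$ by cubes of side $R$, shifted by an independent uniform element of $\{1,\dots,R\}^k$. Apply to the data the kernel of the cube that contains the estimator $\hat u$.

Compare this procedure with the one that uses the cube containing the true $u$. That cube is independent of the data, so the second procedure has error $o(1)$. For any integer $L$, the two cubes differ with probability at most
$$P(|\hat u-u|_\infty>L)+kL/R .$$
Let $p$, then $R$, then $L$ tend to infinity. The other direction is symmetric. ∎

**Proof of Theorem 1.** The set $\mathcal W_p=w(\mathcal T)$ is compact. For fixed $p$, consider SMD in dimension $p'$, indexed by its own parameter $w\in\mathcal W_p$. As $p'\to\infty$, its spikes form a single critical cluster.

Theorem 3 gives convergence to the Airy experiment on finite sets. Applied to two sequences with the same limit, it also gives asymptotic equicontinuity in total variation. By Theorem 2 and Scheffé's lemma, $w\mapsto\mathsf A_w$ is continuous in total variation. A finite net therefore gives convergence in $\Delta$ on all of $\mathcal W_p$.

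Choose $p'=p'(p)\ge p$ so large that this distance is below $1/p$ and all the spikes lie in $[0,2]$. Call the resulting SMD experiment $\mathcal F_p$, and let $\mathcal E_p=(P_{p,\theta})_{\theta\in\mathcal T}$. Index both by $u=(\chi(w_i))_i$.

Proposition 12 gives assumption 1 of Lemma 13. Theorem 3 gives assumption 2, because the two sequences have the same local coordinates. It also gives assumption 3, because the clusters and local coordinates depend only on the sequences $w$, and not on the model or the dimension. Hence $\Delta(\mathcal E_p,\mathcal F_p)\to0$, and the theorem follows from the triangle inequality. ∎

**Proof of Corollary 4.** (a) The limit laws in Theorem 3 are mutually absolutely continuous, which gives contiguity when $d$ is bounded. When $d\to\infty$, the estimator of Proposition 12 separates the two sequences.

(b) On the stated parameter sets, local families have no sub-critical clusters. In a basic model, Section 5.2 and Proposition 7 show that the limiting likelihood ratios are functions of the super-critical $T_C$ and of the critical configuration $a$. Such functions can be approximated in $L^1$ by bounded continuous functions of finitely many coordinates. So the top $K_p$ eigenvalues have the same limit experiment as the whole spectrum. If there is no critical cluster, so do the top $k$.

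By the first inequality in (5.1), the kernels that reconstruct the spectrum from these eigenvalues also work in the other three models. This verifies assumption 3 of Lemma 13. Assumption 2 is inherited from the full experiment. Since $w_i^-$ is bounded, (6.1) gives assumption 1 using only $\lambda_1,\dots,\lambda_k$. ∎

**Scope.** The results concern real Gaussian models with a fixed number of bounded spikes. The noise level is known in SMD, PCA and REG$_0$. The proof gives no rate of convergence in Theorem 1.

## References

1. J. Baik, G. Ben Arous, S. Péché. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. *Ann. Probab.* 33 (2005).
2. D. Banerjee, Z. Ma. Asymptotic normality and analysis of variance of log-likelihood ratios in spiked random matrix models. arXiv:1804.00567.
3. A. Bloemendal, B. Virág. Limits of spiked random matrices I, *Probab. Theory Related Fields* 156 (2013); II, *Ann. Probab.* 44 (2016).
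4. P. Bourgade, K. Mody, M. Pain. Optimal local law and central limit theorem for β-ensembles. *Comm. Math. Phys.* 390 (2022).
5. A. Bykhovskaya, V. Gorin, S. Sodin. How weak are weak factors? Uniform inference for signal strength in signal plus noise models. arXiv:2507.18554.
6. P. Dharmawansa, I. M. Johnstone, A. Onatski. Local asymptotic normality of the spectrum of high-dimensional spiked F-ratios. arXiv:1411.3875; rank-$k$ version, Cambridge Working Papers in Economics 1807 (2018).
7. H. Du, B. Huang. Fluctuations of the Sherrington–Kirkpatrick free energy at critical temperature, arXiv:2607.02172; Overlap distribution of the critical Sherrington–Kirkpatrick model, arXiv:2608.08752.
8. P. Y. Gaudreau Lamarre. Recovering parameters from edge fluctuations: beta-ensembles and critically-spiked models. arXiv:2503.14414.
9. A. Guionnet, M. Maïda. A Fourier view on the R-transform and related asymptotics of spherical integrals. *J. Funct. Anal.* 222 (2005). The Gaussian tilting behind (4.3) follows this paper; see also [7].
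10. D. Holcomb, G. R. Moreno Flores. Edge scaling of the β-Jacobi ensemble. *J. Stat. Phys.* 149 (2012).
11. A. T. James. Distributions of matrix variates and latent roots derived from normal samples. *Ann. Math. Statist.* 35 (1964).
12. K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. *Duke Math. J.* 91 (1998).
13. I. M. Johnstone, Y. Klochkov, A. Onatski, D. Pavlyshyn. Spin glass to paramagnetic transition and triple point in spherical SK model. *J. Stat. Phys.* 191 (2024).
14. I. M. Johnstone, A. Onatski. Testing in high-dimensional spiked models. *Ann. Statist.* 48 (2020).
15. B. Landon. Free energy fluctuations of the 2-spin spherical SK model at critical temperature. arXiv:2010.06691.
16. L. Le Cam. *Asymptotic Methods in Statistical Decision Theory.* Springer, 1986.
17. R. J. Muirhead. *Aspects of Multivariate Statistical Theory.* Wiley, 1982.
18. A. Onatski, M. J. Moreira, M. Hallin. Asymptotic power of sphericity tests for high-dimensional data, *Ann. Statist.* 41 (2013); Signal detection in high dimension: the multispiked case, *Ann. Statist.* 42 (2014).
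19. J. Ramírez, B. Rider, B. Virág. Beta ensembles, stochastic Airy spectrum, and a diffusion. *J. Amer. Math. Soc.* 24 (2011).
20. W. Rudin. *Functional Analysis*, 2nd ed. McGraw-Hill, 1991.
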